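\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\supp}{\mathrm{supp\,}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{ex}{\sc Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[A uniquely ergodic symplectomorphism of the open ball]{A uniquely ergodic symplectomorphism of the open ball, and Brouwer's theorem in higher dimensions}
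\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An area and orientation preserving homeomorphism of the open disc has a fixed point. We show that in every dimension $2n\geq4$ there is a smooth symplectomorphism of the open ball with no periodic points at all. In fact, normalized Lebesgue measure is its only invariant probability measure. In the opposite direction, we use spectral invariants to show that a Hamiltonian which is smooth on the closed ball and vanishes on the boundary always has an interior $1$-periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a classical consequence of Brouwer's translation theorem. Let $B\subset\CC^n=\R^{2n}$ be the open unit ball, with the standard symplectic form $\omega$ and with Lebesgue measure $\mu$, normalized to have mass $1$. Symplectomorphisms are always $C^\infty$.

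\begin{thm}[Brouwer \cite{Br}, Bourgin \cite{Bo}]\label{T:Brouwer}
If $n=1$, then every area and orientation preserving homeomorphism of $B$ has a fixed point.
\end{thm}

Nothing is assumed at the boundary. This is what makes the theorem useful in conservative dynamics, where it produces a closed orbit through any disc-like global surface of section of finite area.

Bourgin asked in 1968 whether Theorem \ref{T:Brouwer} holds in higher dimensions. For volume preserving homeomorphisms Asimov \cite{As} gave counterexamples, see also Alpern \cite{Al}. The symplectic version of the question was taken up by Colvin and Morrison \cite{CM}, who found a fixed point when the map is close to the identity in the fine $C^1$-topology; see also Morrison \cite{Mo} for flows. Fixed points are not hard to avoid in general (Example \ref{Ex:quartic} below), and we claim no novelty for this. But a closed orbit only requires a {\it periodic} point of the return map. As far as we know, it has remained open whether every symplectomorphism of $B$ has one.

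Our main result is that the answer is negative, even if periodic orbits are replaced by arbitrary invariant measures:

\begin{thm}\label{T:main}
For every $n\geq2$ there is a symplectomorphism $\varphi:B\to B$ whose only invariant Borel probability measure is $\mu$.
\end{thm}

A non-empty compact forward invariant set carries an invariant probability measure, and a unique invariant probability measure is ergodic. Hence:

\begin{cor}
The map $\varphi$ has no periodic points and no non-empty compact invariant sets. Every forward orbit accumulates on $\partial B$, and almost every forward orbit is dense in $B$.
\end{cor}

If one only wants to exclude periodic points, then the map can be modelled on any irrational rotation. Write $R_\alpha(z)=e^{2\pi i\alpha}z$, and let $\Ham_c(B)$ be the group of time-one maps of compactly supported Hamiltonians on $B$.

\begin{thm}\label{T:aperiodic}
For $n\geq2$ and any irrational $\alpha\in(0,1)$ there is a symplectomorphism of $B$ without periodic points which agrees on each compact set with $h^{-1}R_\alpha h$, for some $h\in\Ham_c(B)$ depending on the set.
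\end{thm}

In contrast, Theorem \ref{T:Brouwer} does generalize under a boundary condition. In dimension two, every symplectic isotopy of the closed disc is generated by a Hamiltonian satisfying this condition.

\begin{thm}\label{T:closed}
Let $n\geq1$, and suppose that $H\in C^\infty([0,1]\times\overline B)$ vanishes on $[0,1]\times\partial B$. Then the time-one map of $H$ has a fixed point in the open ball $B$.
\end{thm}

\begin{ex}\label{Ex:quartic}
For $n\geq2$ it is not enough in Theorem \ref{T:closed} that the flow preserves $\overline B$. Write $z=(a,b,w)\in\CC\times\CC\times\CC^{n-2}$, $\langle a,b\rangle=\mathrm{Re}(a\bar b)$ and $s=1-|z|^2$, and set
\[
H=2|b|^2\langle a,b\rangle-s\,\mathrm{Re}\,b.
\]
On $\partial B$ this function is invariant under all $R_\alpha$, so its flow preserves $\partial B$. We have
\[
\nabla_aH=2|b|^2b+2(\mathrm{Re}\,b)a,\quad \nabla_wH=2(\mathrm{Re}\,b)w,\quad
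\nabla_bH=4\langle a,b\rangle b+2|b|^2a+2(\mathrm{Re}\,b)b-s.
\]
Suppose that all three vanish at a point with $s>0$. The third gives $b\neq0$. The first two then show that $\mathrm{Re}\,b\neq0$, $a\in\R b$ and $w=0$. By the third again $b$ is real, so $a=-b^2$ and $\nabla_bH=-5b^4+3b^2-1<0$, a contradiction. The periods of non-constant orbits in $\overline B$ are bounded away from zero \cite{Yo}. So for small $t>0$ the time-$t$ map has no fixed point in $B$.
\end{ex}

The closest earlier work to Theorem \ref{T:main} uses the conjugation method of Anosov and Katok \cite{AK}. With it Fayad and Katok \cite{FK} found area preserving diffeomorphisms of the disc and the sphere with three ergodic measures. Le Roux and Seyfaddini \cite{LS} found, on every closed toric manifold, a Hamiltonian diffeomorphism whose only ergodic measures are the volume and the Dirac masses at the fixed points of the torus action. In these constructions the fixed points of the underlying action survive in the limit, and our main task is to get rid of the one at the origin. On closed manifolds of dimension at least four, Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} reduced the number of fixed points of a Hamiltonian homeomorphism to one; their theorem does not concern higher periods. On the positive side, Moreno and van Koert \cite{MvK} obtain interior periodic points for twist maps of Liouville domains with infinite dimensional symplectic homology, a hypothesis which excludes the ball.

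\subsection{Overview of removing the fixed point}\label{S:overview}

From now on $n\geq2$, except in Sections \ref{S:norm} and \ref{S:closed}. We obtain $\varphi$ as a limit of maps
\[
\varphi_{h,\alpha}:=h^{-1}R_\alpha h,\qquad h\in\Ham_c(B),
\]
whose fixed points $h^{-1}(0)$ leave every compact set. It is easy to push the fixed point outwards along a ray by a conjugation. However, this changes the map and its inverse also near the image and the preimage of the ray, and we need the maps to converge. We therefore keep a whole two-dimensional cone of rays away from the region where the map has already been decided. Each push uses up part of the cone, and the main point is that this part can be recovered.

For $\alpha\in(0,1)$ and $z=(z',z_n)\in\CC^{n-1}\times\CC$, consider the indefinite quadratic form
\begin{equation}\label{E:Q}
Q_\alpha(z)=\pi\alpha|z'|^2-\pi(1-\alpha)|z_n|^2 .
\end{equation}
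Its Hamiltonian flow is $\psi^\alpha_t(z)=(e^{2\pi i\alpha t}z',e^{2\pi i(\alpha-1)t}z_n)$, so $\psi^\alpha_1=R_\alpha$. The unit vector $v_\alpha=(\sqrt{1-\alpha},0,\dots,0,\sqrt\alpha)$ lies in $\{Q_\alpha=0\}$. For $I\subset\R$ put
\[
\Sigma_\alpha(I):=\big\{\,r\psi^\alpha_t(v_\alpha)\ \big|\ 0\leq r<1,\ t\in I\,\big\},\qquad \Sigma_\alpha:=\Sigma_\alpha([-4,4]).
\]

\begin{defn}
Let $K\subset B$ be compact. A pair $(h,\alpha)$, with $h\in\Ham_c(B)$ and $\alpha\in(0,1)$ irrational, is {\it admissible for $K$} if $h(K)\cap\Sigma_\alpha=\emptyset$.
\end{defn}

In this case $h^{-1}(0)$, the only periodic point of $\varphi_{h,\alpha}$, lies outside $K$. The following statement is the heart of the paper.

\begin{prop}\label{P:escape}
Let $(h,\alpha)$ be admissible for $K$, and let $K'\subset B$ be any compact set. Then there is $h'$ such that $(h',\alpha)$ is admissible for $K'$ and $\varphi_{h',\alpha}^{\pm1}=\varphi_{h,\alpha}^{\pm1}$ on $K$.
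\end{prop}

This suffices for Theorem \ref{T:aperiodic}. For Theorem \ref{T:main} we alternate it with a step of Anosov--Katok type. Given a homeomorphism $\tau$ of $B$ and $f\in C_c(B)$, let
\[
M(\tau,f):=\sup_\nu\Big|\int f\,d\nu\Big|,
\]
where $\nu$ runs over the $\tau$-invariant Borel measures on $B$ of mass at most $1$.

\begin{prop}\label{P:average}
Let $(h,\alpha)$ be admissible for $K$, and let $f\in C_c(B)$ satisfy $\supp f\subset K$ and $\int f\,d\mu=0$. For all $\eps>0$ and $k\in\N$ there is a pair $(h',\alpha')$, admissible for $K$, with
\[
\big\|\varphi_{h',\alpha'}^{\pm1}-\varphi_{h,\alpha}^{\pm1}\big\|_{C^k(B)}\leq\eps\qquad\mbox{and}\qquad M(\varphi_{h',\alpha'},f)\leq\eps .
\]
\end{prop}

Later applications of Proposition \ref{P:escape} change the map by a large amount, so the usual argument by fast convergence does not preserve this estimate. We use instead:

\begin{prop}\label{P:stable}
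Let $(h,\alpha)$ be admissible for $K$, let $f\in C_c(B)$ be supported in $K$, and suppose that $M(\varphi_{h,\alpha},f)\leq\eps$, where $\eps>0$. Then there are $\delta>0$ and a compact set $K'\supset K$, for which $(h,\alpha)$ is still admissible, such that $M(\tau,f)\leq2\eps$ for every homeomorphism $\tau$ of $B$ with $|\tau^{\pm1}-\varphi_{h,\alpha}^{\pm1}|\leq\delta$ on $K'$.
\end{prop}

\begin{rem}
The construction has no analogue for $n=1$, as it must not: an irrational rotation of the plane is not the time-one map of an indefinite quadratic form.
\end{rem}

\begin{rem}
For $n=1$, Bramham and Pirnapasov \cite{BP} proved Theorem \ref{T:closed}, with a bound on the action, by extending Viterbo's spectral invariants to Hamiltonians that vanish on the boundary of the disc. We use their way of cutting off $H$ in a thin collar, and their observation that orbits in the collar have action close to $\pi\Z$. We combine this with a bound of Kislev and Shelukhin \cite{KS} on $\CP^n$.
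\end{rem}

\begin{rem}
We make no claim about the behavior of $\varphi$ at $\partial B$. We do not know whether a symplectomorphism that is smooth on the {\it closed} ball must have an interior periodic point.
\end{rem}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:aperiodic}}

We now deduce both theorems from the three propositions, starting with the simpler one.

\begin{proof}[Proof of Theorem \ref{T:aperiodic}]
Let $K_0=\emptyset$ and $K_k=\{|z|\leq1-1/k\}$ for $k\geq1$. Starting from $h_0=\mathrm{id}$, Proposition \ref{P:escape} gives pairs $(h_k,\alpha)$, admissible for $K_k$, such that $\varphi_k:=\varphi_{h_k,\alpha}$ satisfies $\varphi_{k+1}^{\pm1}=\varphi_k^{\pm1}$ on $K_k$. The sequences $\varphi_k$ and $\varphi_k^{-1}$ are eventually constant on each compact set, so they converge to mutually inverse symplectomorphisms $\varphi^{\pm1}$ of $B$. A periodic orbit of $\varphi$ would be contained in some $K_k$. It would then be a periodic orbit of $\varphi_k$ in $K_k$, and there is none.
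\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Choose a sequence $(f_k)_{k\geq1}$ that is uniformly dense in the space of all $f\in C_c(B)$ with $\int f\,d\mu=0$, and in which every term is repeated infinitely often. Start with $K_0=\emptyset$, $\delta_0=1$, $h_0=\mathrm{id}$ and any irrational $\alpha_0\in(0,1)$. We construct pairs $(h_k,\alpha_k)$, compact sets $K_k$ and numbers $0<\delta_k\leq\delta_{k-1}$ such that, with $\varphi_k:=\varphi_{h_k,\alpha_k}$ and $\eps_k:=2^{-k}\delta_{k-1}$:
\begin{enumerate}
\item[(a)] $(h_k,\alpha_k)$ is admissible for $K_k$, and $K_k$ contains
\[
L_k:=K_{k-1}\cup\supp f_k\cup\{|z|\leq1-1/k\}.
\]
\item[(b)] $\varphi_k^{\pm1}-\varphi_{k-1}^{\pm1}$ is bounded by $\eps_k$ on $K_{k-1}$, and has $C^k$-norm at most $\eps_k$ on the interior of $K_{k-1}$.
\item[(c)] $\delta_k<\dist(\varphi_k^{\pm1}(K_k),\partial B)$, and $M(\tau,f_k)\leq2\eps_k$ for every homeomorphism $\tau$ of $B$ with $|\tau^{\pm1}-\varphi_k^{\pm1}|\leq\delta_k$ on $K_k$.
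\end{enumerate}
Indeed, Proposition \ref{P:escape} turns $(h_{k-1},\alpha_{k-1})$ into a pair admissible for $L_k$, without changing the map or its inverse on $K_{k-1}$. Proposition \ref{P:average}, applied to this pair with $f_k$ and $\eps_k$, gives $(h_k,\alpha_k)$. Proposition \ref{P:stable} then gives $K_k$ and $\delta_k$, and we decrease $\delta_k$ as necessary.

By (a) and (b), the sequences $\varphi_k$ and $\varphi_k^{-1}$ converge in $C^\infty_{\mathrm{loc}}(B)$. On $K_k$ the limits differ from $\varphi_k^{\pm1}$ by at most $\sum_{j>k}\eps_j\leq\delta_k$, so by (c) they take values in $B$. Hence they are mutually inverse symplectomorphisms $\varphi^{\pm1}$ of $B$, and $M(\varphi,f_k)\leq2\eps_k$ for all $k$.

Let $\nu$ be a $\varphi$-invariant probability measure. Since each $f_k$ is repeated infinitely often, $\int f_k\,d\nu=0$ for all $k$. So $\nu$ annihilates every $f\in C_c(B)$ that $\mu$ annihilates. Thus $\nu$ is a multiple of $\mu$, and $\nu=\mu$.
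\end{proof}

Proposition \ref{P:escape} is proved in Section \ref{S:escape}, and Propositions \ref{P:average} and \ref{P:stable} in Section \ref{S:measures}. Section \ref{S:closed} contains the proof of Theorem \ref{T:closed} and is independent of these.

\section{Preliminaries}

\subsection{The cones $\Sigma_\alpha(I)$}
Our sign convention is $i_{X_H}\omega=-dH$, that is, $X_H=i\nabla H$. A {\it Hopf circle} is an orbit $\{R_sz\,|\,s\in\R/\Z\}$ with $z\neq0$. Note that
\[
0\in\Sigma_\alpha\subset\Sigma_\alpha(\R)\subset\{Q_\alpha=0\},\qquad R_\alpha\Sigma_\alpha(I)=\Sigma_\alpha(I+1).
\]
For compact $I$ the set $\Sigma_\alpha(I)$ is closed in $B$. Since $r\psi^\alpha_t(v_\alpha)$ is continuous in $(r,t,\alpha)\in[0,1]\times\R\times(0,1)$, a compact subset of $B$ that misses $\Sigma_\alpha$ also misses $\Sigma_\beta$ for all $\beta$ near $\alpha$.

\begin{lem}\label{L:cones}
\begin{enumerate}
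\item If $\alpha$ is irrational, then $(r,t)\mapsto r\psi^\alpha_t(v_\alpha)$ is an injective immersion of $(0,1)\times\R$.
\item If $\alpha=p/q$ in lowest terms, then $\Sigma_\alpha(\R)\setminus\{0\}$ is a surface, closed as a subset of $B\setminus\{0\}$. It is invariant under $R_{1/q}$ and meets each Hopf circle in at most $q$ points.
\item Let $G=b\cdot\rho(Q_\alpha)$, where $b\in C_c^\infty(B)$ and $\rho:\R\to\R$ is smooth with $\rho(0)=0$, $\rho'(0)=1$. Then $X_G=bX_{Q_\alpha}$ on $\{Q_\alpha=0\}$. In particular the flow of $G$ preserves this set, and preserves $|z|$ on it.
\end{enumerate}
\end{lem}

\begin{proof}
The first and last coordinates of $v_\alpha$ are non-zero. So $\psi^\alpha_t(v_\alpha)=R_sv_\alpha$ means that $s\equiv\alpha t\equiv(\alpha-1)t$ modulo $1$, that is, $t\in\Z$ and $s\equiv\alpha t$. With $s=0$ this gives the injectivity in (1). The map is an immersion because $X_{Q_\alpha}$ is tangent to the spheres about $0$ and vanishes only at $0$. For $\alpha=p/q$ the same computation gives $s\in\frac1q\Z$. In this case $\Sigma_\alpha(\R)$ is the cone over a closed orbit, and $R_{1/q}$ is a power of $R_\alpha$, which proves (2). For (3), note that $dG=b\,dQ_\alpha$ wherever $Q_\alpha=0$.
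\end{proof}

\subsection{The spectral norm on $\CP^n$}\label{S:norm}
This subsection is used only for Theorem \ref{T:closed}. We regard $B$ as the complement of a hyperplane in $\CP^n$, where lines have area $\pi$. A $1$-periodic orbit $x$ of a Hamiltonian $F$ on $\CP^n$ has action
\[
\Ac_F(x)=\int_0^1F_t(x(t))\,dt-\int u^*\omega\ \in\ \R/\pi\Z,
\]
where $u$ is any disc bounded by $x$. The spectral norm $\gamma(\phi)$ of $\phi\in\Ham(\CP^n)$ is the infimum, over all Hamiltonian isotopies from the identity to $\phi$, of the sum of the spectral invariants of the fundamental class for the isotopy and for its inverse.

\begin{thm}[\cite{Oh1,Oh2,KS}]\label{T:gamma}
The spectral norm has the following properties.
\begin{enumerate}
\item It is a non-degenerate, conjugation invariant norm on $\Ham(\CP^n)$.
\item If $F$ generates $\phi$, then $\gamma(\phi)\equiv\Ac_F(x)-\Ac_F(y)$ modulo $\pi$, for some $1$-periodic orbits $x,y$ of $F$.
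\item $\gamma(\phi)\leq\frac{n}{n+1}\pi$ for all $\phi$.
\end{enumerate}
\end{thm}

Item (2) is the spectrality of the spectral invariants, together with the standard facts that the set of action differences is closed and depends only on $\phi$. Item (3) is due to Kislev and Shelukhin. By the commutator argument of Eliashberg and Polterovich \cite{EP}, item (1) implies that for every non-empty open set $U$
\begin{equation}\label{E:displace}
\inf\big\{\gamma(\phi)\ \big|\ \phi(U)\cap U=\emptyset\big\}>0 .
\end{equation}
Indeed, each such $\phi$ satisfies $4\gamma(\phi)\geq\gamma([g_1,g_2])$ for all Hamiltonian diffeomorphisms $g_1,g_2$ supported in $U$.

\section{Moving the fixed point out of a compact set}\label{S:escape}

In this section we prove Proposition \ref{P:escape}. We fix an irrational $\alpha\in(0,1)$ and drop it from the notation, writing $R$, $Q$, $\psi_t$, $v$, $\Sigma(I)$ and $\Sigma$.

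The first lemma widens the cone avoided by a compact set $C$, without affecting the dynamics on $C$. The idea is to slide a thin piece of $C$ along the flow $\psi_t$. This motion has to be switched on and off somewhere. We switch it on at the cone, and we switch it off much later, when the flow has returned close to the cone.

\begin{lem}\label{L:widen}
For every compact set $C\subset B\setminus\Sigma$ there is $g\in\Ham_c(B)$ such that
\[
gR^{\pm1}=R^{\pm1}g\ \mbox{ on }C\qquad\mbox{and}\qquad g(C)\cap\Sigma([-5,5])=\emptyset .
\]
\end{lem}

\begin{proof}
As $0\notin C$, there are $0<r_0<r_1<1$ with $C\subset\{r_0\leq|z|\leq r_1\}$. Let $\sigma=\{rv\,|\,r_0\leq r\leq r_1\}$. The set $C$ has positive distance from $\Sigma$. So we can choose an integer $T>8$ with $R^T$ so close to the identity that $C$ also misses $R^{\pm T}\Sigma$. Put
\[
J=[-T-4,T+4],\qquad J_0=\big\{t\in J\ \big|\ \dist(t,\{-T,0,T\})\leq4\big\},
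\]
so that $C\cap\Sigma(J_0)=\emptyset$.

Let $\Pi\subset\CC^n$ be the real linear hyperplane orthogonal to $X_Q(v)$. It contains $\sigma$ and is transverse to $X_Q$ along $\sigma$. The map $\Psi:\R\times\Pi\to\CC^n$, $\Psi(t,y)=\psi_t(y)$, is therefore a local diffeomorphism at each point of the compact set $J\times\sigma$. It is injective on this set by Lemma \ref{L:cones}(1). Hence $\sigma$ has an open neighborhood $Y$ in $\Pi\cap B$ such that $\Psi$ embeds $J\times Y$ and
\begin{equation}\label{E:free}
\Psi(J_0\times Y)\cap C=\emptyset .
\end{equation}
We use $(t,y)$ as coordinates on the open tube $\Tc=\Psi((-T-4,T+4)\times Y)$. In these coordinates $X_Q=\partial_t$, the map $R$ is the shift $t\mapsto t+1$, and $Q$ depends only on $y$.

Choose $\chi\in C_c^\infty(Y,[0,1])$ with $\chi=1$ on $\sigma$. For $\eta>0$ let $\rho(s)=\eta\sin(s/\eta)$, and define $U=\chi(y)\rho(Q)$ on $\Tc$. This function is independent of $t$, and
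\[
dt(X_U)=\chi\,\rho'(Q)+\rho(Q)\,dt(X_\chi).
\]
The function $dt(X_\chi)$ is independent of $t$ and compactly supported in $y$, hence bounded. So we can fix $\eta$ small enough that
\begin{equation}\label{E:speed}
|dt(X_U)|\leq2 .
\end{equation}
Finally let $a:\R\to\R$ be smooth and odd, with $a=1$ on $[1,T]$ and $a=0$ on $[T+1,\infty)$. The function $G=a(t)U$ has compact support in $\Tc$. Extend it by zero, and let $g$ be its time-one map.

We check the commutation relations at a point $x\in C$. If $x\notin\Tc$, then none of $x$, $Rx$, $R^{-1}x$ lies in $\supp G$, because $|t|\leq T+1$ on $\supp G$. So $g$ fixes all three points. If $x\in\Tc$, then $4<|t(x)|<T-4$ by \eqref{E:free}. Suppose that $t(x)>0$; otherwise replace $U$ by $-U$ and argue symmetrically. Let $x(s)$ be the trajectory of $X_U$ starting at $x$. It is either constant or has its $y$-coordinate in the compact set $\supp\chi$. By \eqref{E:speed} it therefore exists for $0\leq s\leq1$ and stays in $\{2<t<T-2\}$. Since $U$ is independent of $t$, the curves $R^{\pm1}x(s)$ are trajectories of $X_U$ as well. All three curves lie in $\{1<t<T\}$, where $G=U$. Thus $g(R^{\pm1}x)=R^{\pm1}x(1)=R^{\pm1}g(x)$.

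Now suppose that $z\in\Sigma([-5,5])$ and $g^{-1}(z)\in C$. By Lemma \ref{L:cones}(3) we have $|z|=|g^{-1}(z)|\in[r_0,r_1]$, so $z\in\Psi([-5,5]\times\sigma)$. By the same lemma, $X_G=a(t)\partial_t$ at the points of $\Tc$ with $y\in\sigma$. The time $-1$ map of $a(t)\partial_t$ sends $\pm5$ to $\pm4$, and hence $[-5,5]$ to $[-4,4]$. So $g^{-1}(z)\in\Sigma$, which contradicts $C\cap\Sigma=\emptyset$.
\end{proof}

The second lemma clears any compact set off the cone. Its first step is the familiar removal of a ray from a symplectic manifold, compare \cite{Ta}.

\begin{lem}\label{L:push}
For all compact sets $C\subset B\setminus\Sigma$ and $D\subset B$ there is $g\in\Ham_c(B)$ which is the identity on $C$ and satisfies $g(D)\cap\Sigma=\emptyset$.
\end{lem}

\begin{proof}
Choose $r_2\in(0,1)$ with $D\subset\{|z|<r_2\}$, and $\beta\in C_c^\infty(B\setminus C)$ equal to $1$ on the segment $[0,r_2]v$. The linear function $\ell(z)=\langle iv,z\rangle$, where $\langle\cdot,\cdot\rangle$ is the Euclidean inner product, vanishes on $\R v$ and has $X_\ell=-v$. So $X_{\beta\ell}=-\beta v$ on the diameter $(-1,1)v$. Let $g_1$ be the time-$r_2$ map of $\beta\ell$. Then $g_1^{-1}$ preserves this diameter and its orientation, and sends $0$ to $r_2v$. It therefore maps the ray $\Sigma(\{0\})=[0,1)v$ onto $[r_2,1)v$, which misses $D$. In other words, the compact set $D_1=g_1(D)$ misses $\Sigma(\{0\})$. Consequently there are $\delta>0$ and $0<r_0<r_1<1$ with
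\[
D_1\cap\Sigma([-\delta,\delta])=\emptyset,\qquad D_1\subset\{r_0\leq|z|\leq r_1\}.
\]

By Lemma \ref{L:cones}(1) there is $b\in C_c^\infty(B\setminus C)$ with $b(r\psi_t(v))=t$ for $r_0\leq r\leq r_1$ and $|t|\leq4$. Let $\phi_s$ be the flow of $bQ$. By Lemma \ref{L:cones}(3) it preserves $|z|$ on $\{Q=0\}$, and for such $r,t$ and all $s\geq0$
\[
\phi_s^{-1}\big(r\psi_t(v)\big)=r\psi_{e^{-s}t}(v).
\]
If $4e^{-s}\leq\delta$, it follows that $\phi_s^{-1}(\Sigma)\cap D_1=\emptyset$. So $g=\phi_sg_1$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:escape}]
Put $C=h(K)$, and let $g_1$ be given by Lemma \ref{L:widen}. Since $R^{\pm1}\Sigma\subset\Sigma([-5,5])$, the compact set
\[
C_1=R^{-1}g_1(C)\cup g_1(C)\cup Rg_1(C)
\]
misses $\Sigma$. Let $g_2$ be given by Lemma \ref{L:push} for the sets $C_1$ and $D=g_1h(K')$. Put $g=g_2g_1$ and $h'=gh$. Then $h'(K')\cap\Sigma=\emptyset$. For $x\in C$ we have
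\[
gR^{\pm1}x=g_2R^{\pm1}g_1x=R^{\pm1}g_1x=R^{\pm1}gx .
\]
So $g^{-1}R^{\pm1}g=R^{\pm1}$ on $C$, which says that $\varphi_{h',\alpha}^{\pm1}=\varphi_{h,\alpha}^{\pm1}$ on $K$.
\end{proof}

\section{Proof of Propositions \ref{P:average} and \ref{P:stable}}\label{S:measures}

The next lemma plays the role of the main technical proposition of Le Roux and Seyfaddini \cite{LS}. We need the conjugacy to be compactly supported in $B$ and to fix the cone, so we give a full proof. The device of rearranging small cubes by symplectic maps goes back to Katok \cite{Ka}.

\begin{lem}\label{L:equi}
Let $\beta=p/q\in(0,1)$ be in lowest terms, let $F\in C_c(B\setminus\{0\})$ satisfy $\int F\,d\mu=0$, and let $\eps>0$. Then there is $g\in\Ham_c(B)$ which commutes with $R_\beta$, is the identity on $\Sigma_\beta(\R)$, and satisfies
\begin{equation}\label{E:equi}
\Big|\int_0^1F\big(g(R_sz)\big)\,ds\Big|\leq\eps\qquad\mbox{for all }z\in B.
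\end{equation}
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of order $q$ generated by $R_\beta$. If $g$ commutes with $\Gamma$, then the integral in \eqref{E:equi} does not change when $F$ is replaced by its average over $\Gamma$. So we may assume that $F$ is $\Gamma$-invariant. We may also assume that $|F|\leq1$ and $\eps<1/2$, and it is enough to prove \eqref{E:equi} with $7\eps$ on the right. For a Borel set $A$ write
\[
m(A)=\sup_{z\in B}\ \mathrm{Leb}\{s\in[0,1]\ |\ R_sz\in A\}.
\]
This is subadditive and $\Gamma$-invariant.

\medskip
{\bf Step 1: A fundamental domain.} Let $S$ be an open spherical shell about $0$ that contains $\supp F$ and has compact closure in $B\setminus\{0\}$. Take finitely many real affine hyperplanes, none passing through $0$, which cut $B$ into very small pieces, and add their images under $\Gamma$. Call the components of the complement of these hyperplanes chambers. If the pieces are small enough, the chambers meeting $S$ have closure in $B\setminus\{0\}$ and are permuted freely by $\Gamma$.

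Join two of these chambers by an edge if they share a face of codimension one. The resulting graph is connected, because $S$ is. Lifting a spanning tree of its quotient by $\Gamma$, we get a connected family of chambers with exactly one member in each $\Gamma$-orbit. Let $\Omega_0$ be the interior of the union of their closures, and set
\[
\Omega=\Omega_0\setminus\Sigma_\beta(\R),\qquad W=\Gamma\,\overline{\Omega_0}.
\]
The open set $\Omega_0$ is connected. So is $\Omega$, since by Lemma \ref{L:cones}(2) we have removed a closed submanifold of codimension $2n-2\geq2$. The $\Gamma$-translates of $\Omega$ are pairwise disjoint, and $W$ is a compact subset of $B\setminus\{0\}$ containing $\supp F$. Let $Z$ be the union of $\Sigma_\beta(\R)$ and the hyperplanes. It is a $\Gamma$-invariant null set with $\overline{\Omega_0}\setminus Z\subset\Omega$. In particular $\int_\Omega F\,d\mu=0$.

A hyperplane not containing $0$ meets a Hopf circle in at most two points. With Lemma \ref{L:cones}(2), this shows that $Z$ meets each Hopf circle in a finite set. Consider the time that $s\mapsto R_sz$ spends in the compact set $\{x\in W\,|\,\dist(x,Z)\leq d\}$. As a function of $z$ it is upper semicontinuous, it vanishes outside a fixed compact set, and it decreases pointwise to $0$ as $d\downarrow0$. By Dini's theorem the convergence is uniform. So for small $d$ the compact subset $L=\{x\in\overline{\Omega_0}\,|\,\dist(x,Z)\geq d\}$ of $\Omega$ satisfies
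\begin{equation}\label{E:L}
m(W\setminus\Gamma L)\leq\eps,\qquad\mu(\Omega\setminus L)\leq\eps\mu(\Omega).
\end{equation}
We enlarge $L$ to a connected compact subset of $\Omega$, which preserves \eqref{E:L}.

\medskip
{\bf Step 2: Small cubes.} For $\delta>0$ tile $\R^{2n}$ by closed cubes of side $\delta$ centered at the points of $\delta\Z^{2n}$. Let $\Qc$ be the set of cubes that meet $L$. For $\eta\in(0,1/2)$ and $c\in\Qc$, let $c^-$ be the concentric closed cube of side $(1-\eta)\delta$. Each $c\setminus c^-$ lies in the set $E$ of points that have a real coordinate within $\eta\delta/2$ of $\delta(\Z+\frac12)$.

We claim that $m(E)\to0$ as $\eta\to0$, uniformly in $\delta$. Along $s\mapsto R_sz$ a real coordinate has the form $\delta\lambda\cos(2\pi s+\theta)$ with $\lambda\geq0$. The set of $u\in[-1,1]$ with $\dist(\lambda u,\Z+\frac12)\leq\eta/2$ is empty if $\lambda<1/4$. Otherwise it has measure at most $(2\lambda+2)\eta/\lambda\leq10\eta$. The claim follows because the distribution of $\cos(2\pi s+\theta)$ is a fixed absolutely continuous measure on $[-1,1]$.

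Fix $\eta$ so that $q\,m(E)\leq\eps$ for all $\delta$. Together with \eqref{E:L} this gives
\begin{equation}\label{E:gaps}
m\Big(W\setminus\bigcup_{c\in\Qc}\Gamma c^-\Big)\leq2\eps .
\end{equation}
From now on $\delta$ is so small that all cubes of $\Qc$ lie in $\Omega$, and that $F$ oscillates by at most $\eps$ on each. Let $F_c$ be the value of $F$ at the center of $c$, and let $\bar F$ be the mean of the numbers $F_c$, $c\in\Qc$. By \eqref{E:L} and $\int_\Omega F\,d\mu=0$, the average of $F$ over the union of the cubes is at most $\eps/(1-\eps)\leq2\eps$ in absolute value. Hence
\begin{equation}\label{E:mean}
|\bar F|\leq3\eps .
\end{equation}

\medskip
{\bf Step 3: Realizing permutations.} We claim that for every permutation $\kappa$ of $\Qc$ there is $g_0\in\Ham_c(\Omega)$ with $g_0(c^-)=\kappa(c)^-$ for all $c\in\Qc$.

Since $L$ is connected, and $\Qc$ contains all cubes through any given point of $L$, any two cubes of $\Qc$ are joined by a chain in $\Qc$ in which consecutive cubes share a face of codimension one. So it suffices to realize the transposition of two such neighbors, with support in the interior of their union. They have the form $A_1\times P$ and $A_2\times P$, where $A_1,A_2$ are adjacent squares in one complex coordinate line and $P$ is a cube in the remaining coordinates.

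In the interior of the rectangle $A_1\cup A_2$ choose a smooth convex disc, symmetric about the center of the rectangle, whose interior contains $A_1^-\cup A_2^-$. Away from the center, the square of its gauge function generates a periodic flow, and half a period gives the point reflection. After scaling this function, and modifying it near the center and near the boundary of the disc by composing with a function of one variable, we get a Hamiltonian supported in the disc whose time-one map exchanges $A_1^-$ and $A_2^-$. Multiply it by a function of the remaining coordinates that equals $1$ near $P^-$ and is supported in the interior of $P$. This proves the claim.

\medskip
{\bf Step 4: Choosing the permutation.} Let $N=\lceil\delta^{-1/2}\rceil$, and for $z\in B$ put
\[
O(z)=\{R_{j/(qN)}z\ |\ j\in\Z\},\qquad \Qc(z)=\{c\in\Qc\ |\ c^-\cap O(z)\neq\emptyset\}.
\]
For $z\neq0$ the set $O(z)$ consists of $N$ orbits of $\Gamma$, each of which meets $\Omega$ at most once. So $\#\Qc(z)\leq N$. If $O(z)$ meets $W$, its points are at least a constant times $\delta^{1/2}$ apart. So for small $\delta$ no cube of $\Qc$ contains two of them.

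The set $\Qc(z)$ is determined by the position of $qN$ points, depending linearly on $z$, relative to the $O(1/\delta)$ hyperplanes that contain the faces of the cubes $c^-$. It is thus determined by the signs of $O(N/\delta)$ affine functions on $\R^{2n}$. Hence only $O((N/\delta)^{2n})$ different sets $\Qc(z)$ occur.

Choose $\kappa$ uniformly at random. For fixed $z$, the numbers $F_{\kappa(c)}$ with $c\in\Qc(z)$ are a sample of size at most $N$, drawn without replacement from a population in $[-1,1]$ with mean $\bar F$. By Hoeffding's inequality \cite[Theorems 2 and 4]{Ho}, the estimate
\begin{equation}\label{E:sample}
\Big|\sum_{c\in\Qc(z)}\big(F_{\kappa(c)}-\bar F\big)\Big|\leq\eps N
\end{equation}
fails with probability at most $2e^{-\eps^2N/2}$. Since $(N/\delta)^{2n}e^{-\eps^2N/2}\to0$ as $\delta\to0$, we can fix $\delta$ and $\kappa$ so that \eqref{E:sample} holds for all $z\in B$.

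\medskip
{\bf Step 5: The estimate.} Let $g_0$ realize $\kappa$ as in Step 3, and let $g$ be the product of its $q$ conjugates by elements of $\Gamma$. These have disjoint supports, so $g$ commutes with $\Gamma$. It is supported in $\Gamma\Omega\subset W$, and so it is the identity on $\Sigma_\beta(\R)$.

Define $\tilde F$ to be $F_{\kappa(c)}$ on $\Gamma c^-$ for each $c\in\Qc$, and $0$ elsewhere. The average of $\tilde F$ over $O(z)$ is $\frac1N\sum_{c\in\Qc(z)}F_{\kappa(c)}$. By \eqref{E:mean} and \eqref{E:sample} this is at most $4\eps$ in absolute value. Replacing $z$ by $R_sz$ and integrating over $s$, we get $|\int_0^1\tilde F(R_sz)\,ds|\leq4\eps$ for all $z$. Finally, $|F\circ g-\tilde F|$ is at most $\eps$ on each $\Gamma c^-$, at most $1$ on the rest of $W$, and zero outside $W$. By \eqref{E:gaps}, the left side of \eqref{E:equi} is at most $4\eps+\eps+2\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:average}]
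As $h$ has compact support, $\varphi_{h,\beta}^{\pm1}$ depends continuously on $\beta$ in $C^k(B)$. Choose a rational $\beta\in(0,1)$ so close to $\alpha$ that $h(K)\cap\Sigma_\beta=\emptyset$ and $\|\varphi_{h,\beta}^{\pm1}-\varphi_{h,\alpha}^{\pm1}\|_{C^k(B)}\leq\eps/2$. The function $F=f\circ h^{-1}$ has integral zero and is supported in $h(K)\subset B\setminus\{0\}$. Let $g$ be given by Lemma \ref{L:equi}, and put $h'=g^{-1}h$. Then
\[
\varphi_{h',\beta}=\varphi_{h,\beta}\qquad\mbox{and}\qquad h'(K)\cap\Sigma_\beta=\emptyset .
\]
So for irrational $\alpha'$ close enough to $\beta$, the pair $(h',\alpha')$ is admissible for $K$ and satisfies the $C^k$-estimate.

Let $\nu$ be a $\varphi_{h',\alpha'}$-invariant measure of mass at most $1$. Then $h'_*\nu$ is invariant under $R_{\alpha'}$, and hence under every $R_s$. Since $f\circ(h')^{-1}=F\circ g$, we conclude from \eqref{E:equi} that
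\[
\Big|\int f\,d\nu\Big|=\Big|\int_B\int_0^1F\big(g(R_sz)\big)\,ds\ d(h'_*\nu)(z)\Big|\leq\eps .\qedhere
\]
\end{proof}

Proposition \ref{P:stable} rests on the fact that an orbit of $R_\alpha$ which has left $\Sigma_\alpha$ never returns to it.

\begin{proof}[Proof of Proposition \ref{P:stable}]
Since $h^{\pm1}$ are uniformly continuous, we may conjugate by $h$ and assume that $h=\mathrm{id}$. We again drop $\alpha$ from the notation. Let $V=B\setminus\Sigma$, an open set containing $K$. If the statement fails, then by exhausting $V$ with compact sets we find homeomorphisms $\tau_j$ of $B$, and $\tau_j$-invariant measures $\nu_j$ of mass at most $1$, such that
\[
\tau_j^{\pm1}\to R^{\pm1}\ \mbox{ locally uniformly on }V,\qquad\Big|\int f\,d\nu_j\Big|>2\eps .
\]
After passing to a subsequence there is a measure $\nu$ on $V$, of mass at most $1$, with $\int u\,d\nu_j\to\int u\,d\nu$ for all $u\in C_c(V)$. In particular $|\int f\,d\nu|\geq2\eps$.

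Let $u\in C_c(V\cap RV)$, and let $L\subset V$ be a compact neighborhood of $R^{-1}(\supp u)$. Since $\tau_j^{-1}\to R^{-1}$ uniformly on $\supp u$, the function $u\circ\tau_j$ is supported in $L$ for large $j$. Since $\tau_j\to R$ uniformly on $L$, it converges uniformly to $u\circ R$. So $\int u\circ R\,d\nu=\int u\,d\nu$, and therefore
\begin{equation}\label{E:partial}
\nu(R^{-1}A)=\nu(A)\qquad\mbox{for all Borel sets }A\subset V\cap RV .
\end{equation}

By Lemma \ref{L:cones}(1) the sets $A_l=\Sigma((l,l+1])\setminus\{0\}$, for integers $l\geq4$, are pairwise disjoint and lie in $V$. Moreover $A_{l+1}=RA_l$. By \eqref{E:partial} they all have the same measure, which must be zero. The same applies to the sets $\Sigma([-l-1,-l))\setminus\{0\}$. Thus $\nu$ is carried by $B\setminus\Sigma(\R)$, an $R$-invariant Borel subset of $V\cap RV$. By \eqref{E:partial} again, $\nu$ is an $R$-invariant measure on $B$. Hence $|\int f\,d\nu|\leq M(R,f)\leq\eps$, a contradiction.
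\end{proof}

\section{Proof of Theorem \ref{T:closed}}\label{S:closed}

Let $\varphi$ be the time-one map of $H$ on $\overline B$, and extend $H$ smoothly to $[0,1]\times\CC^n$. We cut it off as in \cite[Section 3]{BP}. Fix a smooth function $\rho:\R\to\R$ with $\rho(s)=s$ for $s\leq0$, $\rho(s)\geq0$ for $s\geq0$, and $\rho(s)=0$ for $s\geq1$. For small $\eps>0$ define
\[
H^\eps_t\big((1+s)w\big)=H_t\big((1+\eps\rho(s/\eps))w\big),\qquad|w|=1,\quad s\geq-1 .
\]
This Hamiltonian is smooth, agrees with $H$ on $\overline B$, and vanishes for $|z|\geq1+\eps$. Its flow preserves the collar $\{1\leq|z|\leq1+\eps\}$. Below, the implied constants depend only on $H$ and $\rho$.

\begin{lem}\label{L:collar}
Let $x$ be a $1$-periodic orbit of $H^\eps$ in the collar. Then its action, computed with a disc in $\CC^n$, is $O(1)$ and lies within $O(\eps)$ of $\pi\Z$.
\end{lem}

\begin{proof}
The function $H_t$ vanishes on $\partial B$, and so do its derivatives tangent to $\partial B$. Hence on the collar $H^\eps_t$ and its derivatives in the $w$-directions are $O(\eps)$, while its radial derivative is $O(1)$. Since $X_{H^\eps}=i\nabla H^\eps$, we get
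\[
\dot x(t)=ib(t)x(t)+O(\eps)
\]
with a real function $b=O(1)$. Put $\theta(t)=\int_0^tb$. Then $e^{-i\theta}x$ has derivative $O(\eps)$. As $x(1)=x(0)$ and $|x(0)|\geq1$, it follows that $\theta(1)$ lies within $O(\eps)$ of $2\pi\Z$. A disc bounded by $x$ has symplectic area
\[
\frac12\int_0^1\langle ix,\dot x\rangle\,dt=\frac12\int_0^1b\,|x|^2\,dt+O(\eps)=\frac{\theta(1)}2+O(\eps),
\]
and the Hamiltonian term in the action is $O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:closed}]
Suppose that $\varphi$ has no fixed point in $B$. Then every $1$-periodic orbit of $H^\eps$ either lies in the collar or is constant with action zero. Put $\lambda=1+2\eps$. The Hamiltonian $F^\eps_t(z)=\lambda^{-2}H^\eps_t(\lambda z)$ has compact support in $B$, so it generates some $\phi^\eps\in\Ham(\CP^n)$. The rescaling multiplies actions by $\lambda^{-2}=1+O(\eps)$. By Lemma \ref{L:collar}, every $1$-periodic orbit of $F^\eps$ therefore has action $O(\eps)$ modulo $\pi$. By Theorem \ref{T:gamma}(2), $\gamma(\phi^\eps)$ lies within $O(\eps)$ of $\pi\Z$. By Theorem \ref{T:gamma}(3) it lies in $[0,\frac n{n+1}\pi]$. Hence
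\[
\gamma(\phi^\eps)\to0\qquad\mbox{as }\eps\to0 .
\]
On the other hand, there is a small open ball $U$ with $\overline U\subset B$ and $\varphi(\overline U)\cap\overline U=\emptyset$. For small $\eps$ we have $\phi^\eps(z)=\lambda^{-1}\varphi(\lambda z)$ on $\overline U$, and this converges uniformly to $\varphi$. So $\phi^\eps(U)\cap U=\emptyset$ for all small $\eps$, which contradicts \eqref{E:displace}.
\end{proof}

\end{document}
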